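\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introconjecture}[introthm]{Conjecture}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
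\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zb}{\overline{\mathbb{Z}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cris}{\mathrm{cris}}

\title{Towards effective Mordell over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use divisors on the reductions of Shimura surfaces, in place of the abelian varieties predicted by the Fontaine--Mazur conjecture, to prove some cases of the effective Mordell conjecture over all totally real fields. These include the Fermat curves of degree divisible by $6$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper is concerned with the following case of the conjectures of \cite{FM95}, and with its Diophantine consequences.

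\begin{introconjecture}\label{conj}
Let $F$ be a totally real number field, and let $\rho : G_F \to \GL_2(\Qb_p)$ be irreducible, finitely ramified and totally odd. Suppose that $\rho$ is potentially crystalline of Hodge--Tate weights $\{0,1\}$ at the places above $p$. Then $\rho$ occurs in $H^1$ of an abelian variety over $F$.
\end{introconjecture}

The known approach has two steps. The first is to show that $\rho$ is potentially modular. This is now possible in wide generality; in the ordinary case, Thorne \cite{Tho26} has done it with no hypothesis on the residual representation. The second is to find the resulting Hilbert modular form in the cohomology of a Shimura curve \cite{Car86b}. This requires either a base field of odd degree or a discrete series component at a finite place, which is why the statement about geometric origin in \cite{Tho26} carries a local hypothesis. For everywhere unramified forms over fields of even degree, the only general construction is conditional on Deligne's conjecture that Hodge classes are absolute \cite{Bla04}.

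The gap matters for the effective Mordell problem. Faltings's method gives a finite list of Galois representations containing all those attached to the rational points of a given curve. To bound heights, one wants an abelian variety for each member of the list (see \cite{AL24}). Extending work of von K\"anel \cite{vK21} over $\Q$, Alp\"oge \cite{Alp21} used this idea to compute the rational points of curves that carry a family of abelian varieties of $\GL_2$-type, such as $x^6+4y^3=1$, over totally real fields of \emph{odd} degree.

We do not prove any new case of Conjecture \ref{conj}. We show instead that it can sometimes be bypassed, with no condition on the degree of the field or on the local components. Our main application is the following.

\begin{introthm}\label{thm_fermat}
There is an algorithm that, given a totally real number field $F$ and a totally positive or totally negative $c \in F$, lists the solutions in $F$ of
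\[ x^3 + cy^6 = 1. \]
In particular, if $6 \mid n$, then the points of the Fermat curve $x^n+y^n=1$ over any totally real number field can be computed.
\end{introthm}

We deduce this from a result about Shimura curves. Let $X/\Q$ be the Shimura curve attached to an indefinite quaternion algebra of discriminant $D>1$. Let $W = \{w_m\}_{m \mid D}$ be its group of Atkin--Lehner involutions, and let $Y \to X$ be the cover given by a full level structure (see \S\ref{subsec_notation}).

\begin{introthm}\label{thm_shimura}
Given a number field $L$, one can compute the set of points $y \in Y(L)$ whose image $x \in X(L)$ satisfies the following conditions:
\begin{enumerate}
\item The image of $x$ in $X/W$ is defined over a totally real field.
\item $w_D(x)$ is not a Galois conjugate of $x$.
\end{enumerate}
\end{introthm}

Condition (1) gives access to Hilbert modular forms. Condition (2) is a limitation of our method, which we have not been able to remove. For the curves of Theorem \ref{thm_fermat}, it can be verified by looking at real points.

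(The preprint \cite{Cub26} takes as a hypothesis an explicit height bound for all plane curves of genus at least 2, which it attributes to a Lean development. We have not examined that source and make no use of it. A bound of that kind over number fields would contain Theorems \ref{thm_fermat} and \ref{thm_shimura}. It would not address Theorem \ref{thm_orders} below, which concerns forms for which no abelian variety is known.)

There are two ingredients in the proof of Theorem \ref{thm_shimura}. The first is a finiteness theorem for Galois representations. Let $\pi$ be a weight 2 representation of $\PGL_2(\mathbb{A}_F)$ with Hecke field $E$, and choose a stable lattice $T_\lambda$ in each of the associated $\lambda$-adic representations. If $v \mid p$ is an ordinary place for $\pi$, let $\mathfrak{b}_v = \prod_{\lambda \nmid p} \lambda^{n_\lambda}$, where $n_\lambda$ is the largest integer such that $\Frob_v$ acts as a scalar on $T_\lambda/\lambda^{n_\lambda}$. Define an ideal of $\cO_E$ by
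\[ \mathfrak{d}_v = (a_v^2-4q_v)\,\mathfrak{b}_v^{-2}. \]

\begin{introthm}\label{thm_orders}
Let $F$ be any totally real number field, and suppose that $\pi$ does not have CM. Then, for every $C$, only finitely many ordinary places $v$ satisfy $\mathbf{N}\mathfrak{d}_v \leq C$.
\end{introthm}

If $\pi$ comes from an elliptic curve, then $\mathfrak{d}_v$ is the discriminant of the endomorphism ring of its reduction (cf.\ \cite{DT02}), and the theorem says that its $j$-invariant is congruent to a given singular modulus at only finitely many ordinary places. In general we use the fact that the \emph{adjoint} representation always occurs in $H^2$ of a Shimura surface $S$. A place $v$ with $\mathfrak{d}_v$ small gives rise to a divisor class of bounded size on $S \bmod v$ that does not lift to characteristic 0. Hilbert schemes show that this happens for only finitely many $v$. When $\pi$ is attached to a point $y \in Y(L)$, the argument gives computable bounds, independent of the height of $y$, for the ordinary congruences between $y$ and any CM point (Theorem \ref{thm_congruences}).

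We get no information about supersingular congruences, and the second ingredient is a way to avoid them. As in the theory of singular moduli \cite{GZ85}, we consider the norm of $\varphi(x)$, where $\varphi$ is a function whose divisor is supported on points with CM by a field $K$. We choose $\varphi$ so that this norm is an element of $K$ of absolute value 1. It is then determined, up to a root of unity, by its valuations at split primes, where all congruences are ordinary. Varying $K$, we obtain many equations in the conjugates of $x$. The Andr\'e--Oort conjecture, now a theorem, shows that under condition (2) they have only finitely many solutions.

The algorithms involve searches for which we give no bound on the running time.

\subsection{Notation}\label{subsec_notation}

Number fields are subfields of $\Qb \subset \C$. We write $G_F = \Gal(\Qb/F)$, $\epsilon$ for the cyclotomic character, $\Frob_v$ for an arithmetic Frobenius element, and $q_v$ for the norm of $v$. A prime $p$ being fixed, $\WW$ is the ring of Witt vectors of $\overline{\F}_p$. A $p$-adic place of $\Qb$ means an embedding of $\Qb$ in an algebraic closure of $\WW[1/p]$. The special fibre of a $\WW$-scheme $\cS$ is denoted $S_0$.

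A weight 2 representation of $\PGL_2(\mathbb{A}_F)$ is a cuspidal automorphic representation $\pi$ generated by a Hilbert newform of parallel weight 2 and trivial character. Its Hecke eigenvalues $a_v$ generate a totally real field $E$. For each $\lambda : E \to \Qb_\ell$ there is a representation $r_{\pi,\lambda}$ of $G_F$ in which $\Frob_v$ has characteristic polynomial $t^2-a_vt+q_v$. If $\pi$ does not have CM, then $\ad^0 r_{\pi,\lambda}$ is irreducible on every open subgroup, and the residual image contains $\SL_2(\F_\ell)$ for all but finitely many $\ell$ \cite[\S 3]{Dim05}. A place $v \mid p$ is ordinary if $\pi_v$ is unramified and $a_v$ is prime to $p$. The roots $\alpha_v,\beta_v$ of $t^2-a_vt+q_v$ have absolute value $q_v^{1/2}$ \cite{Bla06}. If $v$ is ordinary, then $\alpha_v/\beta_v$ is not a root of unity, so $\alpha_v$ and $\beta_v$ are not real.

We fix a maximal order $O$ in an indefinite quaternion algebra over $\Q$ of discriminant $D>1$, and an integer $n_0 \geq 3$ prime to $D$. A QM surface is an abelian surface $A$ with an action of $O$. Their coarse moduli space is $X$. If $\mathfrak{P}_m \subset O$ is the two-sided ideal of reduced norm $m \mid D$, then $w_m(A) = A/A[\mathfrak{P}_m]$. We write $Y$ for the smooth projective curve over $\Z[1/n_0D]$ classifying QM surfaces with an isomorphism $A[n_0] \cong O/n_0O$, and $A_y$ for the surface attached to a point $y$. A point is CM if $\End_O(A) \neq \Z$. If $y \in Y(L)$, then $V_\ell A_y \otimes \Qb_\ell \cong r_{y,\ell}^{\oplus 2}$ for a 2-dimensional representation $r_{y,\ell}$ of $G_L$. It has determinant $\epsilon$, and its Frobenius traces are integers independent of $\ell$.

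`Computable' means computable by an algorithm that always terminates. We use without comment the following standard facts.
\begin{itemize}
\item The theorems of Hermite--Minkowski, Chebotarev and Chevalley--Weil are effective.
\item Hilbert newforms of given level, and their eigenvalues, are computable \cite{DV13}.
\item Hilbert schemes, coherent cohomology and spreading out are computable over rings of $S$-integers, using Gr\"obner bases. In particular, so are the moduli schemes $X$ and $Y$, the action of $W$, and the CM points of given discriminant.
\end{itemize}

\section{Line bundles on surfaces}\label{sec_surfaces}

This section collects the facts about surfaces that we need. The main one is Proposition \ref{prop_rigid}, which says that a rigid surface acquires a new divisor class of bounded size only modulo the divisors of a computable integer.

\subsection{Lattices and crystalline Chern classes}

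\begin{lemma}\label{lem_lattice}
Let $\Lambda$ be a lattice over $\Z$ or $\Z_\ell$, with a non-degenerate integral symmetric form such that $a\Lambda^\vee \subset \Lambda$. Let $P$ be a self-adjoint idempotent of $\Lambda \otimes \Q$ such that $bP\Lambda \subset \Lambda$, and let $\Lambda^P = \Lambda \cap \operatorname{im} P$. Then $ab(\Lambda^P)^\vee \subset \Lambda^P$.
\end{lemma}
\begin{proof}
Since $\Lambda^P$ is saturated, every linear form on it extends to $\Lambda$. Thus $(\Lambda^P)^\vee = P\Lambda^\vee$.
\end{proof}

\begin{proposition}\label{prop_lifting}
Let $p$ be odd. Let $\cS$ be smooth and projective over $\WW$, with all groups $H^j(\cS,\Omega^i)$ free, and let $M = H^2_\cris(S_0/\WW) = H^2_{\mathrm{dR}}(\cS/\WW)$. Then:
\begin{enumerate}
\item The map $c_1 : \NS(S_0) \otimes \Z_p \to M$ has torsion-free cokernel.
\item A line bundle $\cL$ on $S_0$ with $c_1(\cL) \in \Fil^1 M + p^nM$ extends to $\cS \otimes \WW/p^n$.
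\end{enumerate}
\end{proposition}
\begin{proof}
Both parts are in \cite[\S 1]{Ogu79}; see also \cite[\S 3]{BO83}. We recall the proof of the second. Write $\cO_n = \cO_\cS/p^n$. The logarithm identifies $1+p\cO_n$ with $p\cO_n$, so the obstruction to extending $\cL$ lies in $H^2(p\cO_n)$. This group injects into $H^2(\cO_n) = M/(\Fil^1M+p^nM)$, because $H^1(\cO_n) \to H^1(\cO_1)$ is surjective. By the definition of the crystalline Chern class, the image of the obstruction is $\pm c_1(\cL)$.
\end{proof}

\subsection{Rigid surfaces}

Call a connected smooth projective surface in characteristic 0 \emph{$k$-rigid} if its canonical class $K_S$ is ample, $K_S^2 \leq k$, and $H^1(S,T_S)=0$.

\begin{proposition}\label{prop_rigid}
Given $k$, one can compute an even integer $N(k) \geq 2$, and given also $C$, an integer $Q(k,C) \geq 1$, with the following properties. Let $p \nmid N(k)$. Let $\cS$ be smooth and projective over $\WW$, with geometric generic fibre a disjoint union of $k$-rigid surfaces. Then:
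\begin{enumerate}
\item The groups $H^j(\cS,\Omega^i)$ are free, and $K_{S_0}$ is ample.
\item Let $\cL$ be a line bundle on $S_0$ that extends to $\cS \otimes \WW/p^n$, where $n \geq 1$. Suppose that $\cL \cdot K_{S_0} = 0$ on each component, that $|\cL^2| \leq C$, and that the class of $\cL$ is not the specialization of a divisor class on the geometric generic fibre. Then $p^n \mid Q(k,C)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We can assume that $\cS$ is connected. (In (2), the Hodge index theorem shows that $-C \leq \cL^2 \leq 0$ on each component.)

By Bombieri's theorem, $k$-rigid surfaces are embedded by $5K_S$, with one of finitely many Hilbert polynomials. They form a computable locally closed subset of the corresponding Hilbert schemes, and by rigidity this subset is a finite union of open orbits of the projective linear groups. Choosing a point on each, we obtain a complete list of $k$-rigid surfaces, defined over some number field $k_0$. We spread them out to smooth projective schemes over $\cO_{k_0}[1/N(k)]$. Here we choose $N(k)$ divisible by $2\operatorname{disc} k_0$, and such that the Hodge cohomology is locally free, $\cO(1) = \cO(5K)$ is relatively very ample, and $H^0(T)=0$ on every fibre.

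We claim that $\cS$ is the base change to $\WW$ of one of these models. There is such a base change $\cS'$, and a finite extension $V$ of $\WW$, such that $\cS_V$ and $\cS'_V$ have isomorphic generic fibres. We use two theorems of Matsusaka--Mumford \cite[Theorems 1 and 2]{MM64}, which apply because $S_0'$ is not ruled. The first says that $S_0$ is birational to $S_0'$. Since $S_0'$ is minimal of general type, and the two surfaces have the same $K^2$, they are isomorphic. In particular, $K_{S_0}$ is ample. The second says that an isomorphism of generic fibres which respects relatively ample classes extends over $V$. Thus $\operatorname{Isom}_\WW(\cS,\cS')$ has a $V$-point. This scheme is unramified over $\WW$, since $H^0(S_0',T)=0$, so it has a $\WW$-point. This proves the claim, and (1).

Now let $\cL$ be as in (2). By Riemann--Roch, $\cL^{-1}(t_1)$ has a non-zero section for some computable $t_1$. Thus $\cL(-t_1)$ is the ideal sheaf of a curve with one of finitely many Hilbert polynomials. Gotzmann's regularity theorem gives a computable $t$ such that $H^1(\cL(t))=0$ and $H^0(\cL(t)) \neq 0$. A non-zero section then extends modulo $p^n$. Its zero scheme defines a $\WW/p^n$-point of a computable projective scheme $\mathcal{H}$ over $\cO_{k_0}[1/N(k)]$, a finite union of Hilbert schemes of curves on our models.

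Take $Q = Q(k,C)$ to be a positive integer that annihilates the $\Z$-torsion in $\cO_{\mathcal{H}}$. Our curve in $S_0$ does not lie in the closure of the generic fibre of $\mathcal{H}$, since otherwise it would lift to a finite extension of $\WW$. Therefore $Q$ vanishes in the local ring of $\mathcal{H}$ at this point, hence in $\WW/p^n$.
\end{proof}

\section{Shimura surfaces}\label{sec_shimura}

Let $F \neq \Q$ be a totally real field, and let $\pi$ be a weight 2 representation of $\PGL_2(\mathbb{A}_F)$ without CM. In this section we prove Theorem \ref{thm_surface}, and deduce Theorem \ref{thm_orders} from it.

\subsection{Set-up}

Choose a finite place $\mathfrak{q}$ of $F$, and totally positive $e_1,e_2 \in F$ such that none of $e_1$, $e_2$, $e_3 = e_1e_2$ is a square in $F_\mathfrak{q}$. Every place of $F$ unramified in $F(\sqrt{e_1},\sqrt{e_2})$ splits in at least one of the three fields $F(\sqrt{e_i})$. Let $F'$ be one of these fields, and let $\sigma$ generate $\Gal(F'/F)$. Fix a number field $L' \supset F'$ that is Galois over $\Q$.

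Let $B_0$ be the quaternion algebra over $F$ that is split at the given embedding $F \subset \R$, ramified at the other real places, and split at every finite place other than $\mathfrak{q}$. Then $B = B_0 \otimes_F F'$ is a division algebra, split at all finite places and at exactly two real places. Let $G$ be the $\Q$-group with $G(\Q) = B^\times/F'^\times$. Let $\Pi$ be the Jacquet--Langlands transfer to $G$ of the base change of $\pi$ to $F'$. Choose a neat, $\sigma$-stable open compact subgroup $U$ with $(\Pi^\infty)^U \neq 0$. For example, we can intersect a principal congruence subgroup of large level with its conjugate.

Let $S/L'$ be the Shimura surface of level $U$. It carries an action of $\sigma$, defined over $L'$. Its geometric components are quotients of $\mathfrak{h} \times \mathfrak{h}$ by irreducible, cocompact, torsion-free lattices. They are therefore $k$-rigid \cite{MS63}, and the volume formula gives a computable value of $k$.

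We recall the description of the cohomology of $S$. The $\Pi$-isotypic part of $H^2(S(\C),\C(1))$ is $V \otimes (\Pi^\infty)^U$. Here $V$ is the sum of four lines, corresponding to forms of type $dz_1 \wedge dz_2$, $dz_1 \wedge d\overline{z}_2$, $d\overline{z}_1 \wedge dz_2$ and $d\overline{z}_1 \wedge d\overline{z}_2$. An isomorphism $\C \cong \Qb_\ell$ extending $\lambda$ makes $V$ a representation of $G_{L'}$, whose semisimplification is $\End(r_{\pi,\lambda}) = 1 \oplus \ad^0 r_{\pi,\lambda}$ (see \cite{Rei97} and \cite[\S 5]{Nek18}).

We introduce the following notation.
\begin{itemize}
\item $H \subset H^2(S(\C),\Q(1))$ is the part belonging to the $\operatorname{Aut}(\C)$-conjugates of $\Pi$. We write $\dim H = 4m$.
\item $\Lambda \subset H$ is the lattice of integral classes. We write $H_\ell = H \otimes \Q_\ell$ and $\Lambda_\ell = \Lambda \otimes \Z_\ell$.
\item $\T$ is the image in $\End(H)$ of the rational Hecke algebra of level $U$. It is a simple $\Q$-algebra, whose centre is the Hecke field $E' \subset E$ of $\Pi$.
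\item $e$ is the Hecke-equivariant projector onto $H$, and $N_1 \geq 1$ is an integer such that $N_1e$ is a polynomial, with integer coefficients, in the unramified operators $T_w$.
\end{itemize}
We can compute $N_1$ and this polynomial, because the eigensystems in $H^2$ come from newforms and quadratic characters of bounded conductor. The operators $T_w$ are self-adjoint, so Lemma \ref{lem_lattice} and Poincar\'e duality give $N_1\Lambda^\vee \subset \Lambda$. The canonical classes of the components of $S$ belong to one-dimensional automorphic representations, so they are orthogonal to $H$.

\subsection{Divisor classes}

The classes in the next lemma are the analogues of the Hirzebruch--Zagier classes studied in \cite{HLR86}.

\begin{lemma}\label{lem_char0}
The $G_{L'}$-module $H_\ell$ is semisimple. The space $H^{\mathrm{alg}}$ of divisor classes in $H$ has dimension $m$. It is a simple $\T$-module, with $\End_\T(H^{\mathrm{alg}}) = E'$.
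\end{lemma}
\begin{proof}
Since $\Pi$ is a base change, $\sigma$ preserves $V \otimes (\Pi^\infty)^U$. It normalizes the Hecke algebra, so it acts as $s \otimes s'$, where $s \in \GL(V)$ commutes with $G_{L'}$ and has scalar square. As $\sigma$ exchanges the two factors of $\mathfrak{h} \times \mathfrak{h}$, the map $s$ exchanges the two lines of forms of type $(1,1)$. Thus $s$ has two eigenspaces, each containing a non-zero class of type $(1,1)$. These eigenspaces are Galois-stable, so they are isomorphic to $1$ and $\ad^0 r_{\pi,\lambda}$. In particular $V$ is semisimple, and the 1-dimensional eigenspace $V^1$ is of type $(1,1)$.

The sum of the spaces $V^1 \otimes (\Pi^\infty)^U$ over the conjugates of $\Pi$ is stable under $\operatorname{Aut}(\C)$, so it comes from a rational subspace of $H$, of dimension $m$. This subspace consists of divisor classes, by the Lefschetz $(1,1)$ theorem. There are no others in $H$, because a divisor class is fixed by an open subgroup of $G_{L'}$. The last assertion holds because each simple $\T \otimes \C$-module occurs once in $H^{\mathrm{alg}} \otimes \C$.
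\end{proof}

Call a $p$-adic place of $\Qb$ \emph{good} if $p \geq 5$, $p$ is unramified in $L'$, $U$ is hyperspecial at $p$, and the induced place $v$ of $F$ splits in $F'$, say as $v = ww'$.

\begin{proposition}\label{prop_frobenius}
At a good place, $S$ has a smooth projective model $\cS$ over $\WW$. If $\ell \neq p$, then there is an endomorphism $\Phi$ of $H^2(S_0,\Q_\ell(1))$ that preserves $\NS(S_0)_\Q$, commutes with the Hecke operators away from $p$, and satisfies
\[ \Phi^2 - T_w\Phi + q_v = 0. \]
\end{proposition}
\begin{proof}
We take $\cS$ to be the integral canonical model \cite{Rei97,Kis10}. The equation is the congruence relation for a partial Frobenius; see \cite[\S 10]{Car86a} and \cite[Appendix]{Nek18}. We recall the construction.

Choose an imaginary quadratic field $K_0$ in which $p$ splits, and let $M = F'K_0$. Since $M$ splits $B$, the group $G' = (B^\times \times M^\times)/F'^\times$ is the group of similitudes of a hermitian $M$-plane. We can take its signature to be $(1,1)$ at the two real places where $B$ is split, and $(2,0)$ at the others. The kernel of $G' \to G$ is $M^\times$. By Hilbert 90, $S$ is therefore the quotient of a Shimura surface $S'$ for $G'$, of small level hyperspecial at $p$, by a finite group $Z$ of Hecke operators away from $p$ that includes all central ones.

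The surface $S'$ has a smooth projective model $\cS'$ over $\WW$. It classifies, up to prime-to-$p$ isogeny, abelian varieties $A$ with an action of $\cO_M$ of the given signature, a level structure away from $p$, and a prime-to-$p$ polarization, the last taken up to totally positive elements of $\cO_{F',(p)}^\times$ (see \cite[\S 3]{TX16}). Pullback identifies $H^2(S_0)$ with $H^2(S_0')^Z$. Pullback and pushforward both preserve divisor classes, as they are induced by the specialization of the graph of $S' \to S$.

For one of the two primes $\mathfrak{p} \mid p$ of $K_0$, we have $A[\mathfrak{p}^\infty] = \prod_{u \mid p} \mathcal{G}_u$. Each $\mathcal{G}_u$ is a $p$-divisible $\cO_{F',u}$-module of height 2, of dimension 1 if $u \in \{w,w'\}$ and \'etale otherwise. Let $C \subset \mathcal{G}_w[p]$ be a finite flat submodule of order $q_v$, with annihilator $C^\perp \subset A[\overline{\mathfrak{p}}]$. In characteristic 0, the $q_v+1$ quotients $A/(C \oplus C^\perp)$ define a Hecke correspondence lifting $T_w$. In characteristic $p$, taking $C$ to be the kernel of the $q_v$-power Frobenius defines a morphism $f : S_0' \to S_0'$, which commutes with the Hecke operators away from $p$. It raises the deformation parameter of $\mathcal{G}_w$ to the $q_v$th power and does not change that of $\mathcal{G}_{w'}$.

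The locus where $\mathcal{G}_w$ has a non-trivial \'etale part is dense, by Serre--Tate theory. At a geometric point of this locus there are two possibilities for $C$, one connected and one \'etale. Of the $q_v+1$ submodules of a lift, one specializes to the first and $q_v$ to the second. Performing the two quotients one after the other amounts to dividing by $\mathcal{G}_w[p]$, which is a central Hecke operator. It follows that $f$ is purely inseparable of degree $q_v$, and that $T_w = f^* + q_v(f^*)^{-1}$ on $H^2(S_0')^Z$. We take $\Phi = f^*$.
\end{proof}

Fix a good place such that $v$ is ordinary for $\pi$. For $\ell \neq p$, the Frobenius element of $G_{L'}$ acts semisimply on $H_\ell$. Its invariants have dimension $2m$, as do those of each of its positive powers. Let $P$ be the Frobenius-equivariant projector onto these invariants. It is self-adjoint, since Frobenius preserves the cup product. Let
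\[ \cN = e\NS(S_0)_\Q \cap (\NS(S_0)/\mathrm{torsion}). \]
The next proposition is the Tate conjecture for $H$ at this place. (At inert primes, results of this kind are proved in \cite{TX19}.)

\begin{proposition}\label{prop_tate}
The lattice $\cN$ has rank $2m$.
\end{proposition}
\begin{proof}
The space $\cN_\Q$ is a $\T$-module containing $H^{\mathrm{alg}}$, and its dimension is at most $2m$. Since $\T$ is simple, its dimension is $m$ or $2m$. By strong multiplicity one, $\T$ is generated by the Hecke operators away from $p$, and $e$ is also given by such operators. So $\Phi$ acts $\T$-linearly on $\cN_\Q$. If $\cN_\Q = H^{\mathrm{alg}}$, then Lemma \ref{lem_char0} shows that $\Phi$ acts as an element of $E' \subset \R$. This element is a root of $t^2-a_vt+q_v$, which has no real roots.
\end{proof}

\subsection{Bounding the places}

We write $H_\cris = eH^2_\cris(S_0/\WW)$ when $p \nmid N_1$, and $\phi$ for the crystalline Frobenius.

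\begin{theorem}\label{thm_surface}
One can compute an integer $N_2 \geq 1$, and for each $d \geq 1$ an integer $Q_d \geq 1$, with the following property. Let $p \nmid N_2$, and fix a $p$-adic place of $\Qb$ such that $v$ splits in $F'$ and is ordinary for $\pi$. Suppose that $dP\Lambda_\ell \subset \Lambda_\ell$ for every $\ell \neq p$. Then:
\begin{enumerate}
\item $p \mid Q_d$.
\item If $H_\cris^{\phi=p} \subset \Fil^1 H_\cris + p^nH_\cris$, then $p^n \mid Q_d$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $N_2$ to be divisible by $6N_1N(k)\operatorname{disc} L'$, by the primes at which $U$ is not hyperspecial, and by those below the operators used to express $N_1e$. Then our place is good, and $H_\cris$ is an orthogonal direct summand of $H^2_\cris(S_0/\WW)$.

We first bound the discriminant of $\cN$. Let $\ell \neq p$. The Kummer sequence shows that $\NS(S_0) \otimes \Z_\ell \to H^2(S_0,\Z_\ell(1))$ has torsion-free cokernel. By Proposition \ref{prop_tate}, we therefore have $\cN \otimes \Z_\ell = \Lambda_\ell^P$. Lemma \ref{lem_lattice} shows that $dN_1$ annihilates the $\ell$-part of $\cN^\vee/\cN$.

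We claim that the $p$-part is trivial. Since $e$ is an algebraic correspondence, Frobenius has the same characteristic polynomial on $H_\cris$ as on $H_\ell(-1)$ \cite{KM74}. As $v$ is ordinary, $H_\cris$ has slopes $0,1,2$, with multiplicities $m,2m,m$. These multiplicities are also its Hodge numbers. Hence $H_\cris$ is the direct sum of its three isoclinic parts \cite[Theorem 1.6.1]{Kat79}. The part of slope 1 is $H_\cris^{\phi=p} \otimes_{\Z_p} \WW$. It is orthogonal to the other two, so the cup product is perfect on it. Propositions \ref{prop_lifting}(1) and \ref{prop_tate} give $\cN \otimes \Z_p = H_\cris^{\phi=p}$, which proves the claim.

Thus $\cN$ is an integral lattice of rank $2m$ and discriminant at most $(dN_1)^{2m}$. It is orthogonal to the canonical class of each component, hence negative definite. By Minkowski's second theorem, it contains $2m$ independent classes $\delta$ with $|\delta^2| \leq C$, for a computable $C$ depending on $d$. At least one of these lies outside $H^{\mathrm{alg}}$, and so is not a specialization from characteristic 0. Under the hypothesis of (2), a line bundle in this class extends modulo $p^n$, by Proposition \ref{prop_lifting}(2). Both parts now follow from Proposition \ref{prop_rigid}, with $Q_d = Q(k,C)$.
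\end{proof}

To apply this theorem, we use the following formula. Let $\theta$ be an invertible $2 \times 2$ matrix of trace 0, so that $\theta^2$ is a scalar. The orthogonal projection from the matrix algebra onto the span of $1$ and $\theta$ is the identity on scalars, and on matrices of trace 0 it is given by
\begin{equation}\label{eqn_projector}
u \mapsto \frac{\tr(\theta u)}{2\theta^2}\,\theta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_orders}]
Suppose first that $F \neq \Q$. It is enough to consider the places $v$ that split in one of our three fields $F'$. For $\lambda : E \to \Qb_\ell$, let $M_\lambda^0$ be the module of endomorphisms of trace 0 of $T_\lambda \otimes \Zb_\ell$. By the facts recalled in \S\ref{subsec_notation} and Burnside's theorem, there is an integer $a \geq 1$ such that, for every $\lambda$, the image of $\Zb_\ell[G_{L'}]$ in $\Zb_\ell \times \End(M^0_\lambda)$ contains $a$ times this ring. There is also an integer $a' \geq 1$ such that $a'$ times the projector onto any conjugate of $\Pi$ preserves $\Lambda \otimes \Zb$.

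Let $v \mid p$ be ordinary, with $\mathbf{N}\mathfrak{d}_v \leq C$, where we can assume that $C$ is an integer. Let $\ell \neq p$, and let $b$ generate $\mathfrak{b}_v$ at $\lambda$. Then $\theta = (2\Frob_v-a_v)/b$ lies in $M^0_\lambda$. Its square generates $\mathfrak{d}_v$ at $\lambda$, so divides $C!$. On $\End(r_{\pi,\lambda})$, the map $P$ is the projection onto the span of $1$ and $\theta$. By \eqref{eqn_projector} and Lemma \ref{lem_char0}, $dP$ preserves $\Lambda_\ell$, where $d = 2aa'C!$. Theorem \ref{thm_surface} shows that $p \mid N_2Q_d$.

If $F = \Q$, we run the same argument with the surfaces attached to the base change of $\pi$ to a real quadratic field. The same $\theta$ can be used, since $\Frob_v$ and its positive powers have the same centralizer.
\end{proof}

\section{QM surfaces}\label{sec_qm}

Let $L$ be a number field, Galois over $\Q$. Call $y \in Y(L)$ \emph{admissible} if it is not CM and its image in $X/W$ is defined over a totally real field. Galois conjugates of admissible points are admissible. We will prove the following result.

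\begin{theorem}\label{thm_congruences}
One can compute a multiple $N$ of $6n_0D\operatorname{disc} L$, and for each integer $\Delta<0$ an integer $Q(\Delta) \geq 1$, with the following property. Let $y$ be admissible. Let $p \nmid N\Delta$ be a prime split in $\Q(\sqrt{\Delta})$, and view $y$ as a point of $Y(\WW)$ using any $p$-adic place. If $A_y \otimes \WW/p^n$ has an $O$-linear endomorphism $\theta$ with $\theta^2=\Delta$, then $p^n \mid Q(\Delta)$.
\end{theorem}

We first need a finite list of Hilbert modular forms accounting for all admissible points. The argument combines a construction of Ribet \cite[\S 6]{Rib92} with the method of \cite{Alp21}.

\begin{proposition}\label{prop_modularity}
One can compute an integer $\ell_0$ and a finite list of triples $(F,\pi,L')$, where $F \neq \Q$ is totally real, $\pi$ is a weight 2 representation of $\PGL_2(\mathbb{A}_F)$ without CM, and $L' \supset LF$ is a finite Galois extension of $\Q$, with the following property. For each admissible $y$, there is a triple in the list such that:
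\begin{enumerate}
\item $r_{\pi,\lambda}|_{G_{L'}} \cong r_{y,\ell}|_{G_{L'}}$ for every $\ell$ and every $\lambda : E \to \Qb_\ell$.
\item If $\ell>\ell_0$, then the residual image of $r_{y,\ell}|_{G_{L'}}$ contains a conjugate of $\SL_2(\F_\ell)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We can assume that $\sqrt{2} \in L$. Let $F_0$ be the maximal totally real subfield of $L$, and let $A = A_y$. For $g \in \Gal(L/F_0)$, the surfaces ${}^gA$ and $A$ differ by some $w_m$. Hence there is an $O$-linear isogeny $\mu_g : {}^gA \to A$ of degree dividing $D^2$; we take $\mu_1=1$. These isogenies are defined over $L$, because the $n_0$-torsion points are \cite[Theorem 2.4]{Sil92}. Since $\End_O(A)=\Z$, the formula
\[ c(g,h) = \mu_g \circ {}^g\mu_h \circ \mu_{gh}^{-1} \]
defines a cocycle with values in $\Q^\times$. Taking degrees shows that it belongs to an explicit finite set, so we can treat one cocycle at a time.

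Tate's theorem states that $H^2(G_{F_0},\Qb^\times)=0$ for the trivial action. Thus $c$ is the coboundary of a locally constant function $\beta$, which we find by searching. Choose $L_1 \supset L$, Galois over $\Q$, such that $\beta$ factors through $\Gal(L_1/F_0)$. Choose a number field $E_1$ that splits $O \otimes \Q$ and contains the values of $\beta$. The maps $\beta(g)^{-1}\mu_g \circ g$ define an $O$-linear action of $G_{F_0}$ on $V_\ell A \otimes E_{1,\lambda}$, and hence a 2-dimensional representation $\rho_\lambda$ extending $r_{y,\ell}|_{G_{L_1}}$.

The $\rho_\lambda$ form a compatible system, since at an unramified Frobenius element $\mu_g \circ g$ is induced by an endomorphism of the reduction of $A$. They are totally odd, since a complex conjugation exchanges the two summands of the Hodge decomposition and so is not scalar. Thus $\epsilon^{-1}\det\rho_\lambda$ is a totally even character of $\Gal(L_1/F_0)$. We restrict $\rho_\lambda$ to the maximal totally real subfield $F_1$ of $L_1$, so that $\det\rho_\lambda=\epsilon$. The following further properties hold.
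\begin{itemize}
\item $\rho_\lambda$ is absolutely irreducible on every open subgroup, by Faltings's theorem.
\item Its Frobenius traces are algebraic integers satisfying the Weil bound.
\item Its conductor away from $\ell$ divides a computable ideal, because $A$ has good reduction away from $n_0D$ and acquires good reduction everywhere over an extension of bounded degree.
\item It is Barsotti--Tate above $\ell$ if $\ell \nmid n_0D\operatorname{disc} L_1$.
\end{itemize}
For a compatible system with these properties, one can compute an $\ell_0$, depending only on $F_1$, $[E_1:\Q]$ and the bound on ramification, such that the image of $\overline{\rho}_\lambda$ contains a conjugate of $\SL_2(\F_\ell)$ whenever $\ell>\ell_0$. This is \cite[Lemma 3.9]{Alp21}, the effective form of \cite[\S 3]{Dim05}. Since $\SL_2(\F_\ell)$ is generated by elements of order $\ell$, the same holds on any normal subgroup of index less than $\ell$. This will give (2), after increasing $\ell_0$.

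Fix a place $\lambda$ above a prime $\ell>\max(\ell_0,5)$ not dividing $n_0D\operatorname{disc} L_1$. We can list the possibilities for $\overline{\rho}_\lambda$, namely the representations with the given coefficient field, determinant and ramification set whose image contains a conjugate of $\SL_2(\F_\ell)$. Each of them becomes modular of weight 2 over some totally real $F/F_1$ linearly disjoint from its splitting field \cite{Tay02,Sno09}. We find such an $F$ by searching through fields and newforms; an isomorphism of residual representations can be checked on a computable finite set of Frobenius elements.

For $\ell \geq 7$, a finitely ramified Barsotti--Tate representation of determinant $\epsilon$ is modular, provided that its reduction is modular and absolutely irreducible on $G_{F(\zeta_\ell)}$ (\cite{Kis09,BLGG13}; see \cite[Th\'eor\`eme 3.2.2]{BD14}). Hence $\rho_\lambda|_{G_F}$ comes from a weight 2 representation $\pi$, without CM, whose conductor divides a computable ideal. We list all such $\pi$, recognizing those with CM by comparing them with their finitely many quadratic twists unramified outside the level. Let $L'$ be the Galois closure of $L_1F$. Then (1) holds at one embedding, and therefore at all of them, because the Frobenius traces of $r_{y,\ell}$ are integers independent of $\ell$.
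\end{proof}

Fix a triple from this list. Enlarge $L'$, and accordingly $\ell_0$, so that $L'$ contains the three fields $F'$ of \S\ref{sec_shimura}. We say that $y$ \emph{matches} the triple if (1) and (2) hold. Let $M_\ell = \End_O(T_\ell A_y)$, and let $M_\ell^0$ be its submodule of elements of trace 0. The ring $\mathcal{E}_\ell = \Z_\ell \times \End(M_\ell^0)$ acts on $M_\ell[1/\ell] = \Q_\ell \oplus M^0_\ell[1/\ell]$, and $G_{L'}$ acts through this ring.

\begin{lemma}\label{lem_adelic}
One can compute $N_3 \geq 1$ such that, for every matching $y$ and every $\ell$, the image of $\Z_\ell[G_{L'}]$ in $\mathcal{E}_\ell$ contains $N_3\mathcal{E}_\ell$.
\end{lemma}
\begin{proof}
If $\ell>\ell_0$ and $\ell \nmid 6D$, then $M^0_\ell/\ell$ is absolutely irreducible. The image is then all of $\mathcal{E}_\ell$, by Burnside's theorem and Nakayama's lemma.

For each remaining $\ell$, choose $\lambda$, and let $\chi$ be the character of $\End(r_{\pi,\lambda})|_{G_{L'}}$. Since $\pi$ does not have CM, there exist $g_1,\dots,g_{10} \in G_{L'}$ with $\det(\chi(g_ig_j)) \neq 0$. The function $\chi \bmod \ell^n$ factors through a computable finite Galois group, and its values can be computed from Hecke eigenvalues. Increasing $n$, we therefore find an integer $\nu$ such that some determinant of this form has valuation at most $\nu$. This search depends only on $\pi$ and $L'$. If $y$ matches, then the determinant is the discriminant, for the trace form, of the span of the $g_i$ in $\mathcal{E}_\ell$. As $\mathcal{E}_\ell$ has rank 10 and its trace form is integral, this span contains $\ell^\nu\mathcal{E}_\ell$.
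\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_congruences}]
Take $N$ divisible by $6n_0D\operatorname{disc} L$, and by the integers $N_2$ and $N_3$ attached to all triples and all fields $F'$. Let $y$, $p$, $n \geq 1$ and $\theta$ be as in the statement. Choose a triple that $y$ matches, and an $F'$ in which the induced place $v$ of $F$ splits. By Lemma \ref{lem_char0}, we have $H_\ell \cong M_\ell[1/\ell]^m$ as $G_{L'}$-modules, for every $\ell$.

The special fibre $A_0$ of $A_y$ is ordinary. Otherwise $\End_O(A_0) \otimes \Q$ would be a quaternion algebra ramified at $p$, and could not contain $\theta$. Thus $\End_O(A_0) \otimes \Q = \Q(\theta)$, and this field is generated by the Frobenius of $A_0$ over the residue field of $L'$. The eigenvalues of this Frobenius are powers of $\alpha_v$ and $\beta_v$, so $v$ is ordinary for $\pi$.

Let $\ell \neq p$. The Frobenius invariants of $M_\ell[1/\ell]$ are spanned by $1$ and $\theta$. By \eqref{eqn_projector} and Lemma \ref{lem_adelic}, the map $dP$, where $d = 2|\Delta|N_3$, is induced by an element of $\Z_\ell[G_{L'}]$. It therefore preserves $\Lambda_\ell$.

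It remains to check the hypothesis of Theorem \ref{thm_surface}(2). Since $p \nmid 2N_3$, the lattice $\Lambda_p$ is an $\mathcal{E}_p$-module, so $\Lambda_p \cong M_p^m$. Since $p \geq 5$, the integral comparison theorem \cite{FMe87} shows that $H_\cris$ is the Fontaine--Laffaille module of $\Lambda_p(-1)$. The Fontaine--Laffaille functor is fully faithful, and compatible with tensor products, in this range of weights \cite{FL82}. Writing $\mathbb{D} = H^1_{\mathrm{dR}}(A_y/\WW)$, we obtain an isomorphism
\[ H_\cris(1) \cong \End_O(\mathbb{D})^m, \]
compatible with Frobenius and filtrations. It identifies $H_\cris^{\phi=p}$ with
\[ \End_O(A_0[p^\infty])^m = \Z_p[\theta]^m, \]
the equality holding because $A_0$ is ordinary and $p \nmid 2\Delta$. As $\theta$ extends modulo $p^n$, it preserves the Hodge filtration of $\mathbb{D}/p^n$. Thus $\Z_p[\theta] \subset \Fil^0\End_O(\mathbb{D}) + p^n\End_O(\mathbb{D})$, as required.

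We conclude that $p^n \mid Q_d$. We take $Q(\Delta)$ to be the product of these integers over all triples and all $F'$.
\end{proof}

\section{CM divisors}\label{sec_cm}

We keep the notation of \S\ref{sec_qm}, including the integer $N$. We now convert Theorem \ref{thm_congruences} into equations for the conjugates of an admissible point.

Let $K$ be an imaginary quadratic field in which every prime dividing $D$ is inert. Let $r \nmid D$ be a prime, and let $R \subset K$ be the order of conductor $r$. The points of $X(\Qb)$ with $\End_O(A) \cong R$ form a non-empty finite set (see e.g.\ \cite[Appendix]{GR06}). We normalize the isomorphism using the action on the Lie algebra of $A$.

For each prime $q \mid D$, the field $R/q$ acts on the 1-dimensional $O/\mathfrak{P}_q$-vector space $A[\mathfrak{P}_q]$. This determines one of the two isomorphisms $R/q \cong O/\mathfrak{P}_q$, the \emph{orientation} at $q$. The involution $w_q$ reverses the orientation at $q$ and preserves the others. The group $G_K$ preserves all orientations, and complex conjugation reverses all of them. Let $Z_r$ be the sum of the points with some fixed system of orientations. Then:
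\begin{itemize}
\item $Z_r$ is a non-zero divisor defined over $K$, with complex conjugate $w_DZ_r$.
\item The divisors $wZ_r$ ($w \in W$) are pairwise disjoint.
\end{itemize}

\begin{lemma}\label{lem_functions}
For each $n \geq 1$, one can compute the following data:
\begin{enumerate}
\item An imaginary quadratic field $K_n$ in which all primes $q \leq n$, and all primes $q \mid N$, are inert.
\item A non-constant function $\varphi_n \in K_n(X)$ such that $\varphi_n\overline{\varphi}_n=1$ and
\[ \dv\varphi_n = \sum_r c_r(Z_r-w_DZ_r), \]
where $r$ runs over finitely many primes $r>\max(n,N)$ inert in $K_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The existence of $K_n$ is clear. The infinitely many divisors $Z_r-w_DZ_r$ define $K_n$-points of the Jacobian of $X$. By the Mordell--Weil theorem, some non-trivial combination of them is the divisor of a function $\psi \in K_n(X)$, and we find one by searching. Take $\varphi_n=\psi/\overline{\psi}$.
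\end{proof}

\begin{proposition}\label{prop_values}
For each $n$, one can compute a finite set $V_n \subset K_n^\times$ with the following property. If $y$ is admissible, and $x_1,\dots,x_d$ are the Galois conjugates of its image in $X$, then $\prod_{j=1}^d \varphi_n(x_j) \in V_n$.
\end{proposition}
\begin{proof}
Let $\gamma$ denote the product. The $x_j$ are not CM and form a $G_\Q$-orbit, so $\gamma \in K_n^\times$ and $\gamma\overline{\gamma}=1$. In particular, $\gamma$ is a unit at every inert or ramified prime.

Let $p$ be split in $K_n$, and fix a $p$-adic place. Then $p$ divides neither $N$ nor any of the primes $r$. Each zero or pole $z$ of $\varphi_n$ on $Y$ is the canonical lift of an ordinary point, so lies in $Y(\WW)$. On $Y_\WW$ we can therefore write $\dv\varphi_n = \sum_z m_z z + \mathcal{V}$, where $\mathcal{V}$ is vertical. The multiplicities in $\mathcal{V}$ are at most $\val_p(Q')$ in absolute value, for a computable integer $Q' \geq 1$ independent of $p$.

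Let $y'$ be a conjugate of $y$. If $y' \equiv z \bmod p^i$, then $A_{y'} \otimes \WW/p^i$ has an $O$-linear endomorphism whose square is the discriminant $\Delta_z$ of $\End_O(A_z)$. Theorem \ref{thm_congruences} gives $p^i \mid Q(\Delta_z)$. Hence
\[ |\val_p\varphi_n(y')| \leq \val_p\Big(Q'\prod_z Q(\Delta_z)^{|m_z|}\Big). \]
Since $d \leq [L:\Q]$, the fractional ideal $(\gamma)$ belongs to a computable finite set. So does $\gamma$, because $K_n$ has finitely many units.
\end{proof}

Fix $d \geq 1$. Writing $\varphi_n(x_j) = (s_j:t_j) \in \mathbb{P}^1$, define $\Sigma_n \subset X^d$ to be the closed subset given by
\[ \prod_{\gamma \in V_n}\Big(\prod_j s_j-\gamma\prod_j t_j\Big)=0. \]
Let $\Omega \subset X^d$ be the open subset where $x_k \neq w_D(x_j)$ for all $j,k$.

\begin{proposition}\label{prop_finite}
The set $\Omega \cap \Sigma_1 \cap \dots \cap \Sigma_n$ is finite for all sufficiently large $n$.
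\end{proposition}
\begin{proof}
Suppose not. Since $X^d$ is Noetherian, there is then a smooth projective connected curve $\Gamma$ over $\Qb$, and a non-constant map $(x_1,\dots,x_d) : \Gamma \to X^d$, whose image meets $\Omega$ and lies in every $\Sigma_n$.

A given field equals $K_n$ for only finitely many $n$. So, for large $n$, none of the constant maps $x_j$ is a zero or pole of $\varphi_n$. The function $\prod_j \varphi_n \circ x_j$ then takes values in $V_n$, and is constant. Thus $\sum_j x_j^*\dv\varphi_n=0$, where the sum is over the non-constant $x_j$.

Fix one such $j$, and choose $\zeta_n \in \Gamma$ such that $z_n = x_j(\zeta_n)$ is a zero of $\varphi_n$. There is a non-constant $x_k$ such that $z_n' = x_k(\zeta_n)$ is a pole of $\varphi_n$. Passing to an infinite set of $n$, we can assume that $k$ is independent of $n$. The curve $(x_j,x_k)(\Gamma) \subset X \times X$ then contains infinitely many CM points, and dominates both factors. By the Andr\'e--Oort theorem \cite{Tsi18}, it is a component of a Hecke correspondence. In particular, there is an integer $h$ such that $A_{z_n}$ and $A_{z_n'}$ are related by an $O$-linear isogeny of degree $h$, for every $n$ in our set.

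Let $n>h$, and let $q \mid h$ be prime. Then $q$ is inert in $K_n$, and the endomorphism rings of $A_{z_n}$ and $A_{z_n'}$ are both maximal at $q$. The lattices in $V_qA_{z_n}$ that are stable under $O \otimes \cO_{K_n}$ are the $q^iT_qA_{z_n}$ if $q \nmid D$, and the $\mathfrak{P}_q^iT_qA_{z_n}$ if $q \mid D$. It follows that $z_n' = w(z_n)$ for some $w \in W$. The two points therefore have the same conductor $r$. As one is a zero and the other a pole, one lies in $Z_r$ and the other in $w_DZ_r$. This forces $w=w_D$.

Thus $x_k$ and $w_D \circ x_j$ agree at infinitely many points of $\Gamma$, and so are equal. This contradicts the assumption that the image of $\Gamma$ meets $\Omega$.
\end{proof}

\section{Deduction of Theorems \ref{thm_fermat} and \ref{thm_shimura}}

\begin{proof}[Proof of Theorem \ref{thm_shimura}]
It is enough to compute a finite set containing the points in question, since the conditions can then be tested one point at a time. In particular, we can assume that $L$ is Galois over $\Q$.

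If $y \in Y(L)$ has CM by an order $R \subset K$, then its endomorphisms are defined over $L$ \cite[Theorem 2.4]{Sil92}, so $K \subset L$. By the theory of complex multiplication, $L$ also contains the ring class field of $R$. We can therefore list the CM points of $Y(L)$.

For each $d \leq [L:\Q]$, compute $\Sigma_1,\Sigma_2,\dots \subset X^d$ in turn, until $\Omega \cap \Sigma_1 \cap \dots \cap \Sigma_n$ is finite. This process terminates, by Proposition \ref{prop_finite}. Suppose that $y$ is not CM and satisfies (1) and (2), and let $x_1,\dots,x_d$ be the conjugates of $x$. Then $(x_1,\dots,x_d)$ lies in every $\Sigma_n$, by Proposition \ref{prop_values}. It lies in $\Omega$, by (2) and because $w_D$ is defined over $\Q$. Thus $x$ is a coordinate of one of the points that we have computed.
\end{proof}

Taking $D=6$ gives a criterion that makes no reference to Shimura curves.

\begin{corollary}\label{cor_curves}
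Let $C$ be a smooth projective curve over a totally real field $F$. Let $s : C \to \mathbb{P}^1$ be a non-constant map, defined over $F$, whose ramification indices are divisible by $2$ above $0$ and by $6$ above $\pm\sqrt{-3}$. Then one can compute the set of $P \in C(F)$ such that $-s(P)$ is not a Galois conjugate of $s(P)$.
\end{corollary}
\begin{proof}
Let $D=6$ and $n_0=5$. We use the description of $X$ given in \cite[\S 3.1]{Elk98}. The curve $X/W$ has a coordinate $t$ for which the elliptic points, of orders $2,4,6$, are $t=0,1,\infty$. We have $\Q(X) = \Q(u,u')$, where $u^2=-t$ and $u'^2=3(t-1)$. The involution $w_6$ fixes the points above $t=0$, so it is $(u,u') \mapsto (-u,u')$.

Let $s_X=u'/u$. Then $t=3/(s_X^2+3)$ and $s_X \circ w_6=-s_X$. The composite $Y \to X \to \mathbb{P}^1$ given by $s_X$ has ramification index $2$ at all points above $0$, has index $6$ at all points above $\pm\sqrt{-3}$, and is unramified elsewhere. By Abhyankar's lemma, the normalization of $C \times_{\mathbb{P}^1} Y$ is finite \'etale over $C$.

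By the Chevalley--Weil theorem, we can compute a number field $L$ such that, for every $P \in C(F)$, there is $y \in Y(L)$ whose image $x \in X$ satisfies $s_X(x)=s(P)$. Then $t(x) \in \mathbb{P}^1(F)$. If $w_6(x)$ is a Galois conjugate of $x$, then $-s(P)$ is a Galois conjugate of $s(P)$. The result now follows from Theorem \ref{thm_shimura}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fermat}]
Let $C$ be the smooth projective model of $x^3+cy^6=1$. The function $x$ has ramification index $6$ above the cube roots of unity, and $2$ above $\infty$. Corollary \ref{cor_curves} therefore applies to each of the functions
\[ s_1=\frac{1-x}{1+x}, \qquad s_2=\frac{3}{2x+1}, \]
since both send the primitive cube roots of unity to $\pm\sqrt{-3}$, and their zeroes are at $x=1$ and $x=\infty$, respectively. Negating $s_1$ replaces $x$ by $1/x$, and negating $s_2$ replaces $x$ by $-1-x$.

We can thus compute all solutions, apart from those for which the set of Galois conjugates of $x$ is stable under both of these involutions. The two involutions generate a group of order $6$, which permutes transitively the six open intervals making up
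\[ \mathbb{P}^1(\R) - \{-2,-1,-\tfrac12,0,1,\infty\}. \]
On the other hand, the conjugates of $x$ are all at most $1$ if $c$ is totally positive, and all at least $1$ if $c$ is totally negative. In either case they miss one of the intervals. The remaining solutions therefore have $x \in \{-2,-1,-\frac12,0,1\}$, and can be found directly.

Finally, if $6 \mid n$, then a solution $(x,y)$ of $x^n+y^n=1$ gives the solution $(x^{n/3},y^{n/6})$ of our equation with $c=1$.
\end{proof}

\begin{thebibliography}{BLGG13}

\bibitem[Alp21]{Alp21} L.~Alp\"oge, \emph{Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem[AL24]{AL24} L.~Alp\"oge and B.~Lawrence, \emph{Conditional algorithmic Mordell}, preprint, 2024.

\bibitem[BLGG13]{BLGG13} T.~Barnet-Lamb, T.~Gee and D.~Geraghty, \emph{Congruences between Hilbert modular forms: constructing ordinary lifts, II}, Math. Res. Lett. 20 (2013).

\bibitem[BO83]{BO83} P.~Berthelot and A.~Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).

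\bibitem[Bla04]{Bla04} D.~Blasius, \emph{Elliptic curves, Hilbert modular forms, and the Hodge conjecture}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press, 2004.

\bibitem[Bla06]{Bla06} D.~Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, in Noncommutative geometry and number theory, Vieweg, 2006.

\bibitem[BD14]{BD14} C.~Breuil and F.~Diamond, \emph{Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[Car86a]{Car86a} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

\bibitem[Car86b]{Car86b} H.~Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem[Cub26]{Cub26} \emph{An explicit conditional height bound for perfect cuboids}, arXiv:2612.17510.

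\bibitem[DV13]{DV13} L.~Demb\'el\'e and J.~Voight, \emph{Explicit methods for Hilbert modular forms}, in Elliptic curves, Hilbert modular forms and Galois deformations, Birkh\"auser, 2013.

\bibitem[Dim05]{Dim05} M.~Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem[DT02]{DT02} W.~Duke and \'A.~T\'oth, \emph{The splitting of primes in division fields of elliptic curves}, Experiment. Math. 11 (2002).

\bibitem[Elk98]{Elk98} N.~Elkies, \emph{Shimura curve computations}, in Algorithmic number theory (ANTS-III), Springer, 1998; arXiv:math/0005160.

\bibitem[FL82]{FL82} J.-M.~Fontaine and G.~Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).

\bibitem[FM95]{FM95} J.-M.~Fontaine and B.~Mazur, \emph{Geometric Galois representations}, in Elliptic curves, modular forms, and Fermat's last theorem, Int. Press, 1995.

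\bibitem[FMe87]{FMe87} J.-M.~Fontaine and W.~Messing, \emph{$p$-adic periods and $p$-adic \'etale cohomology}, Contemp. Math. 67 (1987).

\bibitem[GR06]{GR06} J.~Gonz\'alez and V.~Rotger, \emph{Non-elliptic Shimura curves of genus one}, J. Math. Soc. Japan 58 (2006).

\bibitem[GZ85]{GZ85} B.~Gross and D.~Zagier, \emph{On singular moduli}, J. Reine Angew. Math. 355 (1985).

\bibitem[HLR86]{HLR86} G.~Harder, R.~Langlands and M.~Rapoport, \emph{Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen}, J. Reine Angew. Math. 366 (1986).

\bibitem[Kat79]{Kat79} N.~Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

\bibitem[KM74]{KM74} N.~Katz and W.~Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem[Kis09]{Kis09} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

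\bibitem[Kis10]{Kis10} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[MM64]{MM64} T.~Matsusaka and D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. 86 (1964).

\bibitem[MS63]{MS63} Y.~Matsushima and G.~Shimura, \emph{On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes}, Ann. of Math. 78 (1963).

\bibitem[Nek18]{Nek18} J.~Nekov\'a\v{r}, \emph{Eichler--Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[Ogu79]{Ogu79} A.~Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque 64 (1979).

\bibitem[Rei97]{Rei97} H.~Reimann, \emph{The semi-simple zeta function of quaternionic Shimura varieties}, Lecture Notes in Math. 1657, Springer, 1997.

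\bibitem[Rib92]{Rib92} K.~Ribet, \emph{Abelian varieties over $\Q$ and modular forms}, in Algebra and topology 1992, KAIST, 1992.

\bibitem[Sil92]{Sil92} A.~Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).

\bibitem[Sno09]{Sno09} A.~Snowden, \emph{On two dimensional weight two odd representations of totally real fields}, preprint, 2009.

\bibitem[Tay02]{Tay02} R.~Taylor, \emph{Remarks on a conjecture of Fontaine and Mazur}, J. Inst. Math. Jussieu 1 (2002).

\bibitem[Tho26]{Tho26} J.~A.~Thorne, \emph{Towards the Fontaine--Mazur conjecture for $\GL_2$}, arXiv:2608.07186.

\bibitem[TX16]{TX16} Y.~Tian and L.~Xiao, \emph{On Goren--Oort stratification for quaternionic Shimura varieties}, Compos. Math. 152 (2016).

\bibitem[TX19]{TX19} Y.~Tian and L.~Xiao, \emph{Tate cycles on some quaternionic Shimura varieties mod $p$}, Duke Math. J. 168 (2019).

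\bibitem[Tsi18]{Tsi18} J.~Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal{A}_g$}, Ann. of Math. 187 (2018).

\bibitem[vK21]{vK21} R.~von K\"anel, \emph{The effective Shafarevich conjecture for abelian varieties of $\GL_2$-type}, Forum Math. Sigma 9 (2021).

\end{thebibliography}

\end{document}
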